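\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Reciprocal periods of closed characteristics]{The sum of the reciprocal periods on a possibly degenerate convex hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
Call a strictly convex hypersurface of $\R^{2n}$ \textit{sparse} if the reciprocals of the periods of its prime closed characteristics have a finite sum. We prove, in every dimension and with no non-degeneracy assumption, that the rational Morse theory of a sparse hypersurface is perfect, as for an irrational ellipsoid. One non-degenerate prime orbit of odd index, or two with different ratios of mean index to period, therefore force the sum to diverge. This is a weak form of prime number growth.
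\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $\Sigma\subset\R^{2n}=\mathbb{C}^n$, $n\geq2$, be a smooth closed hypersurface of positive curvature surrounding the origin, and let $H$ be the positively $2$-homogeneous function equal to $1$ on $\Sigma$. A \textbf{closed characteristic} $x$ is a periodic solution of $\dot z=i\nabla H(z)$ on $\Sigma$, with a chosen period $T_x$, taken up to time shift. It is an iterate $y^k$ of a unique prime one. We write $i(x)$ for its Ekeland index, $\Delta(x)=\lim i(x^k)/k$ for its mean index and $\rho(x)=\Delta(x)/T_x$ for its \textit{ratio}. We say that $x$ is \textbf{visible} if its rational local homology (Section \ref{prelim}) is not zero. For instance, a non-degenerate prime orbit is visible, whatever happens to its iterates. Finally $\Sigma$ is \textbf{sparse} if
$$\sigma:=\sum_{y\text{ prime}}\frac{1}{T_y}<\infty .$$
We will prove the following.

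\begin{thm}\label{main}
Let $\Sigma$ be sparse.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item The visible closed characteristics have pairwise distinct periods $c_1<c_2<\cdots$, which are the Ekeland--Hofer critical values of $\Sigma$. The rational equivariant local homology of the $k$-th one is one-dimensional and lies in degree $2k-2$.
\item They all have the same ratio $\rho$, and $2k\leq\rho\,c_k\leq2(k+n-1)$ for every $k$.
\item Their periods lie in at most $12n^2$ commensurability classes, and at most $n$ prime closed characteristics have all their iterates visible.
\end{enumerate}
\end{thm}

Read backwards, this deduces a growth rate from information on finitely many orbits. Let $\pi(T)$ be the number of prime closed characteristics of period at most $T$.

\begin{cor}\label{cor}
Suppose that $\Sigma$ carries one of the following:
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
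\item a non-degenerate prime closed characteristic of odd index;
\item two non-degenerate prime closed characteristics with different ratios, or with the same index, or with the same period;
\item $n+1$ prime closed characteristics with all iterates visible;
\item more than $12n^2$ visible closed characteristics with pairwise incommensurable periods.
\end{enumerate}
Then $\sum 1/T_y=\infty$. In particular $\limsup_{T\to\infty}\pi(T)(\log T)^{1+\varepsilon}/T=\infty$ for every $\varepsilon>0$.
\end{cor}

Nothing is assumed here about the remaining closed characteristics. The problem behind these statements is whether Hingston's growth theorem for closed geodesics on the two-sphere \cite{Hi} has an analogue for closed characteristics in all dimensions.

\begin{question}\label{Q}
If $\Sigma$ has infinitely many prime closed characteristics, is $\pi(T)$ eventually bounded below by a positive multiple of $T/\log T$?
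\end{question}

We do not settle this question. Our bound loses a factor $(\log T)^{\varepsilon}$ and holds only along a sequence. It also leaves open the existence of a hypersurface with infinitely many prime orbits that satisfies all the conclusions of Theorem \ref{main}.

Growth in $\R^4$ is studied in \cite{R4}. In higher dimensions, Fernandes and Pering \cite{FP} obtain the rate $T/\log T$ for fiberwise star-shaped hypersurfaces in certain cotangent bundles, under a topological condition on the base. For convex hypersurfaces in $\R^{2n}$, the earlier results of which we are aware conclude from hypotheses such as (a)--(d) only that there are infinitely many prime orbits. Ekeland and Hofer \cite{EH} proved that $c_k/k$ converges when the number of prime orbits is finite. Convergence is open in general (see \cite{LZh}), and part (ii) above gives it for sparse hypersurfaces. The work closest to ours is the following theorem of \c{C}ineli, Ginzburg and G\"urel.

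\begin{thm}[\cite{CGG}]\label{CGG}
Suppose that a dynamically convex star-shaped hypersurface has finitely many prime closed characteristics. Then its filtered symplectic homology is one-dimensional at every positive action and over every field. Its visible closed characteristics have distinct periods and the same ratio.
\end{thm}

Theorem \ref{main} replaces finiteness by sparseness in the rational part of this statement, for convex hypersurfaces. We borrow the plan of \cite{CGG}, which combines a bound on the lifetime of homology classes, the Smith inequality and index recurrence. See also \cite{CGG2}, and \cite{Sh} for the Smith inequality in Hamiltonian dynamics. The plan needs a time at which all orbits recur simultaneously, and an infinite family need not have one. Nor can one just discard the long orbits: the recurrence times of a large finite family may be much rarer than the periods of the orbits left out.

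We get around this by first showing that the visible periods lie in finitely many commensurability classes. The equality case of the Smith inequality implies that the number of visible orbits with period in a typical interval differs from its mean by a bounded amount, however long the interval. Distinct commensurability classes make uncorrelated contributions to this number, and each adds on average at least $1/12$ to its variance. Once there are finitely many classes, a long orbit has only a small chance of disturbing a recurrence time of the short ones.

Section \ref{prelim} sets up the variational problem, and Section \ref{smith} contains the Smith theory. The variance argument is in Section \ref{variance}, and the proof of Theorem \ref{main} is completed in Section \ref{end}.

\section{Preliminaries}\label{prelim}

From now on $\Sigma$ is sparse. Only finitely many closed characteristics then have period below a given bound, so the set $\cS$ of all periods is closed and discrete. We call $t>0$ \textit{regular} if $t\notin\cS$. If $t$ is regular, so is $t/p$ for every positive integer $p$.

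We use Clarke's dual action principle in homogeneous form; see \cite{Ek,EH}. Let $E$ be the space of $H^1$ loops $\R/\Z\to\mathbb{C}^n$ modulo constants, and let $H^*$ be the Legendre transform of $H$. Put
$$\Psi_t(u)=\frac1t\int_0^1H^*(-i\dot u)\,ds-\frac12\int_0^1\langle-i\dot u,u\rangle\,ds,\qquad X_t=\{\Psi_t<0\}.$$
The functional $\Psi_t$ is homogeneous of degree $2$ and invariant under the action of $S^1$ by time shift. The open cones $X_t$ increase with $t$. The critical point equation is $-i\dot u=t\nabla H(u+\text{const})$, so circles of critical rays correspond to closed characteristics of period $t$. If $u(s)=v(ps)$ then $\Psi_t(u)=p\,\Psi_{t/p}(v)$. Hence
\begin{equation}\label{fixed}
(E,X_t)^{\Z_p}\cong(E,X_{t/p}).
\end{equation}

The next lemma is the usual saddle point reduction.

\begin{lemma}\label{reduction}
Fix $t_0>0$. There are a finite-dimensional invariant subspace $E_N\subset E$ and a proper invariant $\mathcal{C}^1$ function $h$, from an open subset of its unit sphere to $(0,t_0)$, such that projection and normalization give equivariant homotopy equivalences $X_t\to\{h<t\}$ for all $t\leq t_0$. The critical set of $h$ at level $t$ consists of one circle $S_x$ for each closed characteristic $x$ of period $t$, and $h$ is smooth near it.
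\end{lemma}

\begin{proof}
Suppose $H''\leq\Lambda$ away from the origin. Choose $N$ with $2\pi N>\Lambda t_0$, and let $E_N$ be spanned by the Fourier modes $1,\dots,N$. On the span of the other modes the area term of $\Psi_t$ is at most $\|\dot u\|^2/4\pi N$, whereas $(H^*)''\geq1/\Lambda$. So for $t\leq t_0$ the functional is uniformly convex on each fiber of $E\to E_N$.

Let $u(t,v)$ be the minimizer over $v\in E_N$ and $\psi_t(v)$ the minimum. Then $u$ is continuous, $\psi$ is $\mathcal{C}^1$ and $2$-homogeneous, and $\partial_t\psi_t(v)<0$ for $v\neq0$. The projection $X_t\to\{\psi_t<0\}$ has convex fibers and an equivariant section. On the part of the unit sphere where $\psi_{t_0}<0$ we define $h$ by $\psi_{h(v)}(v)=0$. Its critical points are those of the functions $\psi_t$, by Euler's identity.

It remains to check smoothness. The minimizer satisfies $-i\dot u=\nabla H(tu+w)$, where $w$ is a trigonometric polynomial of degree at most $N$ depending continuously on $(t,v)$. Thus $u(t,v)$ is continuous in the $\mathcal{C}^1$ topology. Near a critical point $\dot u$ does not vanish, and the implicit function theorem in $\mathcal{C}^1$ applies.
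\end{proof}

The Morse index of $S_x$ is the Ekeland index $i(x)\geq0$. Its nullity $\nu(x)$, counting the direction of the circle, is one less than the dimension of the fixed space of the linearized flow in $\R^{2n}$ at time $T_x$. Since $i(x)\leq 2nN$ and $N$ may be taken linear in $t_0$, all ratios are bounded by a constant $\rho_{\max}$. We need two standard facts from iteration theory. The first is
\begin{equation}\label{mean}
\Delta(x)-2n\leq i(x)\leq i(x)+\nu(x)\leq\Delta(x)-1,
\end{equation}
for which see \cite{Lo}. The second follows from Bott's formula, and is part of the common index jump and index recurrence theorems.

\begin{lemma}[\cite{LZ,GG}]\label{recurrence}
Let $y$ be prime, $l_0\geq1$ and $\eta>0$. There are an even integer $M>0$ and $\varepsilon>0$ with the following property. Suppose that $K$ is a positive multiple of $M$, and that $K\theta$ is $\varepsilon$-close to an integer whenever $e^{2\pi i\theta}$ is a Floquet multiplier of $y$ with $\theta\in(0,1)$. Then there is an even integer $d$ such that $|K\Delta(y)-d|<\eta$ and $i(y^{K+l})=d+i(y^l)$ for $1\leq l\leq l_0$.
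\end{lemma}

The \textit{local homology} of $x$ over a field $\F$ is
$$L_*(x;\F)=H_*\big(\{h<T_x\}\cup S_x,\{h<T_x\};\F\big).$$
It does not depend on $N$, and it vanishes outside the degrees $i(x),\dots,i(x)+\nu(x)$. By (\ref{mean}),
\begin{equation}\label{support}
L_j(x;\F)\neq0\quad\Longrightarrow\quad\Delta(x)-2n\leq i(x)\leq j\leq\Delta(x)-1 .
\end{equation}
We denote by $C_x(z)$ the Poincar\'e polynomial of the rational $S^1$-equivariant homology of the same pair. The following lemma goes back to Gromoll and Meyer \cite{GM}; for closed characteristics see \cite{WHL}.

\begin{lemma}\label{local}
The Poincar\'e polynomial of $L_*(x;\Q)$ is $(1+z)C_x(z)$. Moreover, for every prime $y$:
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item $\dim L_*(y^k;\F)$ is bounded independently of $k$ and $\F$;
\item $r_y(k):=C_{y^k}(1)$ is a periodic function of $k$;
\item there is $p_y\geq2$ such that, if $p>p_y$ is a prime number not dividing $k$, both $L_*(y^k;\F_p)$ and its $\Z_p$-equivariant version have Poincar\'e polynomial $(1+z)C_{y^k}(z)$.
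\end{enumerate}
\end{lemma}

\begin{proof}
Points of $S_{y^k}$ have stabilizer $\Z_k$. Let $G_k$ be the integral local homology of the restriction of $h$ to an invariant slice. It is a finitely generated graded $\Z_k$-module. The pair defining $L_*(y^k)$ is, after excision, the mapping torus of a generator of $\Z_k$ acting on the slice. If $k$ is invertible in $\F$, the Wang sequence therefore identifies $L_*(y^k;\F)$ with $H_*(S^1;\F)$ tensored with the invariant part of the slice homology. Over $\Q$ this invariant part is the equivariant local homology, which proves the first assertion.

Let $d$ be the least common multiple of the orders of those Floquet multipliers of $y$ that are $k$-th roots of unity. Then $d$ divides $k$, it takes finitely many values, and $\nu(y^d)=\nu(y^k)$. The fixed set of $\Z_{k/d}$ is the variational problem for $y^d$, and it contains the whole kernel of the Hessian. By the equivariant splitting lemma, $G_k$ is obtained from $G_d$ by shifting degrees by $i(y^k)-i(y^d)$ and multiplying the action of the generator by $(-1)^{i(y^k)-i(y^d)}$. By Bott's formula the parity of $i(y^k)$ depends only on that of $k$. This gives (a) and (b).

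Choose $p_y$ so that no $G_d$ has $p$-torsion for $p>p_y$. If also $p\nmid k$, the invariant parts over $\F_p$ and $\Q$ have the same graded dimension. The group $\Z_p$ then acts freely near $S_{y^k}$, and the quotient is again the mapping torus of a generator of $\Z_k$. This gives (c).
\end{proof}

\section{Smith theory for the sublevel sets}\label{smith}

For regular $t$ we put $V_*(t)=H_*(E,X_t;\F)$, and we denote its Poincar\'e polynomial by $P_t(z)$. When $\F=\F_p$ we write $b_p(t)$ for its dimension. For small $t$ the set $X_t$ is empty and $P_t=1$. Since $S^1$ acts on $X_t$ without fixed points, $P_t(-1)=1$ for all regular $t$. The space $V_*(t)$ is locally constant in $t$, and if exactly one period $T$ lies between regular times $t<t'$ there is an exact sequence
\begin{equation}\label{les}
\cdots\to\bigoplus_{T_x=T}L_j(x)\to V_j(t)\to V_j(t')\to\bigoplus_{T_x=T}L_{j-1}(x)\to\cdots
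\end{equation}
Set $C=1+\inf\{t\mid X_t\neq\emptyset\}$.

\begin{lemma}\label{life}
Let $t$ be regular. Then
$$\dim V_j(t)\leq\sum_{t<T_x<t+C}\dim L_j(x),$$
and if $t>C$ also
$$\dim V_j(t)\leq\sum_{t-C<T_x<t}\dim L_{j-1}(x).$$
\end{lemma}

\begin{proof}
By (\ref{les}) it suffices to prove that $X_s\to X_{s+c}$ is null-homotopic for all $s>0$ and $c>C-1$. Let $u*v$ be the loop that runs through $u$ in time $s/(s+c)$ and then through a translate of $v$ in the remaining time. Then
$$\Psi_{s+c}(u*v)=\Psi_s(u)+\Psi_c(v).$$
Speeding up $u$ gradually, we deform the inclusion inside $X_{s+c}$ to $u\mapsto u*0$. Now fix $v\in X_c$. The maps $u\mapsto(u\cos\alpha)*(v\sin\alpha)$, $0\leq\alpha\leq\pi/2$, deform this to a constant.
\end{proof}

We use the following form of Smith theory \cite[Chapter VII, \S1]{Br}. Let $G=\Z_p$ act on a compact pair $(Y,A)$ with finite-dimensional cohomology over $\F_p$. Then $\dim H^*(Y^G,A^G)\leq\dim H^*(Y,A)$. If equality holds, $H^*_G(Y,A)$ is isomorphic as a graded vector space to $H^*(Y,A)\otimes H^*(BG)$, and its restriction to the fixed pair is injective. Lemma \ref{reduction} lets us apply this to $(E,X_t)$ for regular $t$. In view of (\ref{fixed}) we get
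\begin{equation}\label{ineq}
b_p(t/p)\leq b_p(t).
\end{equation}

For a finite set $F$ of prime orbits, let $\sigma(F)=\sum_{y\notin F}1/T_y$. Given $0<a<a'$, put $J_m=[p^ma,p^ma']$. By dominated convergence,
\begin{equation}\label{count}
\lim_{m\to\infty}\frac{\#\{y^k\mid y\notin F,\ kT_y\in J_m\}}{|J_m|}=\sigma(F).
\end{equation}

\begin{prop}\label{bounded}
There is $B$ such that $b_p(t)\leq B$ for all prime numbers $p$ and all regular $t$. In particular $r_y(k)\leq B$ for all $y$ and $k$.
\end{prop}

\begin{proof}
Fix $F$ with $C\sigma(F)<1$. Given $p$ and $t$, take an interval $[a,a']$ of regular times containing $t$. By (\ref{ineq}) we have $b_p(s)\geq b_p(t)$ for every regular $s\in J_m$. By (\ref{count}), for large $m$ there is a regular $s\in J_m$ such that all periods in $(s,s+C)$ come from iterates of orbits in $F$ only. Lemma \ref{life} gives
$$b_p(t)\leq b_p(s)\leq\sum_{y\in F}\Big(1+\frac{C}{T_y}\Big)\sup_{k,\F}\dim L_*(y^k;\F)=:B .$$
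Finally $2r_y(k)=\dim L_*(y^k;\Q)\leq\dim L_*(y^k;\F_p)\leq2B$ by (\ref{les}).
\end{proof}

When equality holds in (\ref{ineq}), we can say exactly how $P_t$ changes.

\begin{lemma}\label{step}
Let $t<t'$ be regular, with exactly one period $T$ between them. Assume that $T\notin p\cS$, that equality holds in (\ref{ineq}) at $t$ and $t'$, and that $p>p_y$ for each prime $y$ having an iterate of period $T$. Then, over $\F_p$,
$$P_{t'}(z)-P_t(z)=(z^2-1)\sum_{T_x=T}C_x(z).$$
\end{lemma}

\begin{proof}
Let $G=\Z_p$. As $p\cS\subset\cS$, there is no period between $t/p$ and $t'/p$. So $X_t^G\to X_{t'}^G$ is a homotopy equivalence. Since $H^*_G(E,X_{t'})$ injects into the equivariant cohomology of the fixed pair, it also injects into $H^*_G(E,X_t)$. We obtain a short exact sequence
$$0\to H^*_G(E,X_{t'})\to H^*_G(E,X_t)\to H^*_G(X_{t'},X_t)\to0 .$$
The first two terms have Poincar\'e series $P_{t'}/(1-z)$ and $P_t/(1-z)$. Every $y^k$ of period $T$ has $p\nmid k$, so by Lemma \ref{local}(c) the third term has Poincar\'e series $(1+z)\sum C_x$.
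\end{proof}

For each prime number $p$ we now fix an interval $[a,a']$ of regular times on which $b_p$ takes its maximal value $B_p$, and we reserve the notation $J_m$ for its dilates. By (\ref{ineq}),
$$b_p(t)=b_p(t/p)=B_p\qquad\text{for all regular }t\in J_m,\ m\geq1 .$$

\begin{defi}
Let $R>0$, let $F$ be a finite set of prime orbits, and let $p>\max_{y\in F}p_y$. A time $t$ is \textbf{$R$-clean} for $(F,p)$ if the interval $[t-R,t+R]$ lies in some $J_m$ with $m\geq1$, misses $p\cS$, and contains no multiple of $T_y$ for any prime $y\notin F$.
\end{defi}

Lemma \ref{step} applies at every period in the interior of such an interval. By (\ref{count}), the proportion of $J_m$ taken by the times that are not $R$-clean is at most
\begin{equation}\label{dirty}
2R\big(\sigma(F)+\sigma/p\big)+o(1)\qquad\text{as }m\to\infty .
\end{equation}
We can make this as small as we like by choosing first $F$ and then $p$.

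\section{Commensurability classes of visible periods}\label{variance}

Let $\mathcal V$ be the set of prime orbits with a visible iterate. We divide it into \textit{classes} according to commensurability of periods. For $y\in\mathcal V$ let $K_y$ be a period of $r_y$, and extend $r_y$ periodically to $\Z$. For $\ell>0$ the function
$$Z_y^\ell(t)=\sum_{t<kT_y\leq t+\ell}r_y(k)$$
has period $K_yT_y$ and mean value $\lambda_y\ell$, where $0<\lambda_y\leq B/T_y$.

Let $\Omega$ be the closure of the image of $\R$ in $\prod_{y\in\mathcal V}\R/K_yT_y\Z$, with its Haar probability measure. We regard the $Z_y^\ell$ as random variables on $\Omega$. Their sum $Z^\ell$ is integrable, with mean $\lambda\ell$ where $\lambda=\sum\lambda_y$. For a finite set $F$, the partial sum $Z_F^\ell$ over $F\cap\mathcal V$ agrees with $Z^\ell$ outside a set of measure at most $\ell\sigma(F)$. An event defined by finitely many of the variables $Z_y^\ell$ has boundary of measure zero. By Weyl's equidistribution theorem, its probability is then the limit of the proportion of times in $J_m$ at which it occurs.

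\begin{lemma}\label{var}
Suppose that, for every $\ell$, the variable $Z^\ell$ lies almost surely in an interval of length $2D$. Then $\mathcal V$ has at most $12D^2$ classes.
\end{lemma}

\begin{proof}
The variance of $Z^\ell$ is at most $D^2$. For a class $\mathcal C$ let $Z^\ell_{\mathcal C}=\sum_{y\in\mathcal C}Z_y^\ell$ and $\lambda_{\mathcal C}=\sum_{y\in\mathcal C}\lambda_y>0$. If $T_y/T_{y'}$ is irrational, $\Omega$ projects onto the product of the two corresponding circles, so $Z_y^\ell$ and $Z_{y'}^\ell$ are independent. All terms are non-negative and $Z^\ell$ is essentially bounded, so we may pass to the limit in finite sums and obtain
$$D^2\geq\operatorname{Var}Z^\ell=\sum_{\mathcal C}\operatorname{Var}Z^\ell_{\mathcal C}\geq\sum_{\mathcal C}\operatorname{dist}(\lambda_{\mathcal C}\ell,\Z)^2 .$$
The last inequality holds because $Z^\ell_{\mathcal C}$ is integer-valued with mean $\lambda_{\mathcal C}\ell$. Each term on the right is a periodic function of $\ell$ with average $1/12$.
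\end{proof}

\begin{prop}\label{finite}
The set $\mathcal V$ has finitely many classes.
\end{prop}

\begin{proof}
Put $D_0=2n+C\rho_{\max}$. Fix $0<\ell\leq\ell'$ and a pair $(F,p)$, and work over $\F_p$. Let $t$ be a large $(\ell'+C)$-clean time such that $t$, $t+\ell$ and $t+\ell'$ are regular.

Let $s\in[t,t+\ell']$ be regular. By Lemma \ref{life} and (\ref{support}), each degree occurring in $V_*(s)$ is within $D_0$ of $\rho s$, where $\rho$ is one of the finitely many ratios of orbits in $F$. If $t$ is large in terms of $F$ and $\ell'$, the ranges of degrees belonging to distinct ratios stay far apart throughout $[t,t+\ell']$. We may thus write $P_s=\sum_\rho P_s^\rho$, and Lemma \ref{step} gives, separately for each $\rho$,
$$P^\rho_s(z)-P^\rho_t(z)=(z^2-1)\sum_{t<T_x<s,\ \rho(x)=\rho}C_x(z).$$
Setting $z=1$ shows that $m_\rho=P^\rho_s(1)$ does not depend on $s$, and $\sum m_\rho\leq B$. The derivative of $P_s^\rho$ at $z=1$ is within $m_\rho D_0$ of $m_\rho\rho s$. So differentiating at $z=1$ and summing over $\rho$, we find
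$$\Big|Z_F^{s-t}(t)-\frac{s-t}{2}\sum_\rho m_\rho\rho\Big|\leq BD_0 .$$
Using this for $s=t+\ell$ and $s=t+\ell'$ gives
$$\Big|Z_F^\ell(t)-\frac{\ell}{\ell'}Z_F^{\ell'}(t)\Big|\leq2BD_0 .$$

By (\ref{dirty}) and equidistribution, the last inequality holds on $\Omega$ with probability at least $1-2(\ell'+C)(\sigma(F)+\sigma/p)$. Letting $p\to\infty$ and then enlarging $F$, we conclude that $|Z^\ell-\ell Z^{\ell'}/\ell'|\leq2BD_0$ almost surely. As $\ell'\to\infty$, each $Z_y^{\ell'}/\ell'$ tends uniformly to $\lambda_y$, so $Z^{\ell'}/\ell'\to\lambda$ in $L^1$. Hence $|Z^\ell-\lambda\ell|\leq2BD_0$ almost surely, and Lemma \ref{var} applies.
\end{proof}

\section{Perfectness of sparse hypersurfaces}\label{end}

A class may a priori contain infinitely many orbits. The next lemma produces recurrence times in spite of this.

\begin{lemma}\label{times}
There is $\delta>0$ such that, for every finite set $F$ of prime orbits, the times $t$ with the following property make up a proportion at least $\delta-o(1)$ of $J_m$. Whenever an iterate $x$ of an orbit in $F\cap\mathcal V$ has period in $(t,t+C)$, there is an even integer $d$ with
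$$i(x)\geq d\qquad\text{and}\qquad\rho(x)\,t<d+1 .$$
The constant $\delta$ does not depend on $F$ or $p$.
\end{lemma}

\begin{proof}
By Proposition \ref{finite} we can choose a finite set $F_0\subset\mathcal V$ that meets every class and satisfies
$$(C+1)\sum_{y\in\mathcal V\smallsetminus F_0}\frac1{T_y}<\frac12 .$$
Take $\eta>0$ with $(1+\rho_{\max})\eta<1$, and $l_0\geq(C+1)/\min\cS$. Apply Lemma \ref{recurrence} to the orbits of $F_0$, with common constants $M$ and $\varepsilon$.

Let $\Gamma\subset\R$ be the group generated by the numbers $1/MT_y$ and $\theta/T_y$, where $y\in F_0$ and $\theta$ runs over the angles of $y$ in that lemma. The dual group $\widehat\Gamma$ is a torus in which $\R$ is dense. For each class, the elements of $\Gamma$ that are rational multiples of its reciprocal periods form an infinite cyclic group $\frac1\tau\Z$, with $\tau>0$ depending on the class. Let $U\subset\R$ be the preimage of a small ball in $\widehat\Gamma$ centered at the image of $\eta/2$. It has a positive density $2\delta$. If the ball is small enough, every large $t\in U$ has two properties:
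\begin{itemize}
\item[-] for each $y\in F_0$ we have $0<t-KT_y<\eta$ for some $K$ as in Lemma \ref{recurrence};
\item[-] for each class we have $0<t-\mu\tau<\eta$ for some integer $\mu$.
\end{itemize}
An iterate of $y\in F_0$ with period in $(t,t+C)$ is then $y^{K+l}$ with $1\leq l\leq l_0$. Its index is at least the even integer $d$ of Lemma \ref{recurrence}, and $\rho(y)t<d+\eta+\rho_{\max}\eta<d+1$. So the orbits of $F_0$ satisfy the required condition.

Now let $y\in\mathcal V\smallsetminus F_0$, and take $\tau$ and $\mu$ for its class. Write $\Z\tau+\Z T_y=\Z g$ with $g>0$, and $T_y=qg$. If a multiple of $T_y$ lies in $(t,t+C)$, it lies in the open interval $(\mu\tau,\mu\tau+C+1)$. As $\mu$ runs over $\Z_q$, the number $\mu\tau$ runs once over the multiples of $g$ modulo $T_y$. So this happens for at most $(C+1)/g$ of the $q$ residues.

The residue of $\mu$ is equidistributed as $t$ runs over $U$. Indeed, by the definition of $\tau$, the group $\Gamma$ has index $q$ in $\Gamma'=\Gamma+\frac1{q\tau}\Z$. The kernel of $\widehat{\Gamma'}\to\widehat\Gamma$ therefore has order $q$. It preserves the condition defining $U$ and permutes the residues of $\mu$ transitively.

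Thus the times at which $y$ has an iterate with period in $(t,t+C)$ have relative density at most $(C+1)/T_y$ in $U$. Removing them for all $y\in(F\cap\mathcal V)\smallsetminus F_0$ leaves a set of density at least $\delta$.
\end{proof}

\begin{prop}\label{one}
For every sufficiently large prime number $p$ we have $b_p(t)=1$ at all regular times.
\end{prop}

\begin{proof}
Choose $F$ with $2C\sigma(F)<\delta/2$, and let $p>\max_{y\in F}p_y$ satisfy $2C\sigma/p<\delta/2$. By (\ref{dirty}) there are arbitrarily large regular $C$-clean times $t$ with the property of Lemma \ref{times}.

Suppose that $V_j(t)\neq0$ over $\F_p$. Lemma \ref{life} provides $x$ and $x'$, with periods in $(t,t+C)$ and $(t-C,t)$ respectively, such that $L_j(x;\F_p)\neq0$ and $L_{j-1}(x';\F_p)\neq0$. Both are iterates of orbits in $F$, and by Lemma \ref{local}(c) both are visible. By (\ref{support}), $j$ is within a bounded distance of both $\rho(x)t$ and $\rho(x')t$. As $F$ is finite, this forces $\rho(x)=\rho(x')$ when $t$ is large. With $d$ as in Lemma \ref{times}, we then have
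$$d\leq i(x)\leq j\leq\Delta(x')\leq\rho(x)\,t<d+1 .$$
So $V_*(t)$ is concentrated in even degrees, and $B_p=b_p(t)=P_t(-1)=1$. Since $B_p$ is the maximum of $b_p$ and the Euler characteristic is always $1$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{one} and universal coefficients, $V_*(t)$ has dimension at most one over $\Q$. Its Euler characteristic is $1$, so it is one-dimensional and lies in an even degree $2N(t)$, the same as over $\F_p$ for large $p$. Thus $X_t$ is a rational homology sphere of dimension $2N(t)-1$, empty if $N(t)=0$. By the Gysin sequence, its Fadell--Rabinowitz index \cite{FR} is $N(t)$.

Let $T$ be a period, and let $t<T<t'$ be close to it. For large $p$ all the hypotheses of Lemma \ref{step} hold, since $b_p\equiv1$ and $T<p\min\cS$. Hence
$$z^{2N(t')}-z^{2N(t)}=(z^2-1)\sum_{T_x=T}C_x(z).$$
By (\ref{les}) and Lemma \ref{local} we have $\sum_{T_x=T}C_x(1)\leq1$. So either no orbit of period $T$ is visible and $N$ does not change, or exactly one is visible, $C_x(z)=z^{2N(t)}$, and $N$ increases by one. The Ekeland--Hofer critical values are by definition the times at which the Fadell--Rabinowitz index of $X_t$ jumps. This proves (i).

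Let $x_k$ be the visible orbit of period $c_k$. Its local homology lies in degrees $2k-2$ and $2k-1$, so (\ref{support}) gives
\begin{equation}\label{ck}
2k\leq\rho(x_k)\,c_k\leq2(k+n-1).
\end{equation}
For $y\in\mathcal V$, the periods of the visible iterates of $y$ have bounded gaps by Lemma \ref{local}(b). Since $N$ is monotone, (\ref{ck}) yields $2N(t)/t\to\rho(y)$. So $\rho(y)$ does not depend on $y$, which proves (ii).

It follows from (\ref{ck}) that $0\leq\rho t/2-N(t)\leq n$ for regular $t$. Hence $Z^\ell(t)=N(t+\ell)-N(t)$ is within $n$ of $\rho\ell/2$ for almost every $t>0$. By (\ref{count}) the same holds for $Z^\ell_F(t)$, outside a proportion $\ell\sigma(F)+o(1)$ of $J_m$. Using equidistribution and enlarging $F$, we get $|Z^\ell-\rho\ell/2|\leq n$ almost surely on $\Omega$. By Lemma \ref{var} there are at most $12n^2$ classes.

Finally, (\ref{ck}) gives $c_{k+n}-c_k\geq2/\rho$ for all $k$. By Dirichlet's theorem, any $n+1$ prime orbits have iterates whose periods lie in an interval of length less than $2/\rho$. By (i), these iterates cannot all be visible. This proves (iii).
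\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A non-degenerate prime orbit $y$ has $C_y(z)=z^{i(y)}$. So each of (a)--(d) contradicts a conclusion of Theorem \ref{main}, and $\Sigma$ is not sparse. A bound $\pi(T)=O\big(T/(\log T)^{1+\varepsilon}\big)$ would make $\sum1/T_y$ converge, by partial summation.
\end{proof}

\end{document}
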